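\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{section}
\makeatletter
\let\c@equation\c@theorem
\makeatother

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\DD}{\mathcal D}
\newcommand{\OO}{\mathcal O}
\newcommand{\XX}{\mathcal X}
\newcommand{\YY}{\mathcal Y}
\newcommand{\HH}{\mathcal H}
\newcommand{\bD}{\mathbf D}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Derived equivalences of $\DD$-modules]{Derived equivalences of $\DD$-modules\\ on uniruled varieties}
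\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Orlov conjectured that a smooth complex projective variety is determined by its derived category of coherent $\DD$-modules. We describe how this can fail for uniruled varieties. Suppose that $X$ and $Y$ have equivalent categories, and that either the top Segre number of $X$ is nonzero or the equivalence has a holonomic kernel. We prove that $X$ and $Y$ are smooth fibrations over a common base with rationally connected fibers, and that they are isomorphic unless they are swept out by projective planes lying in these fibers. Examples show that the exception occurs and that the assumption cannot be omitted. The proof uses reduction modulo primes to construct a birational map between the cotangent bundles.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective variety of dimension $n\ge 1$, and let $\bD(X)$ be the bounded derived category of coherent $\DD_X$-modules. A conjecture attributed to Orlov asserts that a $\CC$-linear exact equivalence $\bD(X)\simeq\bD(Y)$ forces $X\cong Y$. It is known for abelian varieties by work of Arinkin and Favero; see \cite{Fa}. \par\smallskip

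For uniruled varieties the conjecture needs to be corrected. The Radon transform \cite{Br} relates $\DD$-modules on a projective space and on its dual, and in families it gives equivalences between non-isomorphic projective bundles. So the problem is to understand how far apart $X$ and $Y$ can be. \par\smallskip

Our main result says that the basic features of this example are always present. Write $s(X)=\int_X c(\Omega_X)^{-1}$ for the top Segre number. By a {\it plane} in $X$ we mean the image of a nonconstant morphism $g:\PP^2\to X$ such that $g^*T_X$ is globally generated on every line. We say that planes {\it sweep out} $X$ if a very general point of $X$ lies on one of them.

\begin{theorem}\label{main}
Let $X$ and $Y$ be smooth projective varieties with $\bD(X)\simeq \bD(Y)$. Assume that $s(X)\ne0$, or that the equivalence is given by a holonomic kernel. Then there exist a smooth projective variety $Z$ and smooth morphisms
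$$
\varphi:X\to Z,\qquad \psi:Y\to Z
$$
with rationally connected fibers. Moreover, either $X\cong Y$, or both $X$ and $Y$ are swept out by planes contained in the fibers.
\end{theorem}

The base $Z$ may be a point, and then the content lies in the last assertion. We deduce the conjecture for large classes of uniruled varieties.

\begin{corollary}\label{cor}
Under the assumptions of Theorem \ref{main}, one has $X\cong Y$ in each of the following cases:
\begin{enumerate}
\item[(i)] $X$ has no smooth morphism, the constant one included, whose fibers are rationally connected of dimension at least $2$;
\item[(ii)] $\dim X\le 2$;
\item[(iii)] $X$ has Picard number one and $T_X$ is not big.
\end{enumerate}
In particular, every smooth hypersurface $X\subset\PP^{n+1}$ of degree at least $3$, with $n\ge2$, is determined by $\bD(X)$.
\end{corollary}

Reduction modulo $p$ has been used to study homomorphisms and bimodules of rings of differential operators on affine varieties in \cite{Ts,BK,Kon,Ti}. There one recovers a map of cotangent bundles from the centers of the rings. The projective case raises three further issues:
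\begin{enumerate}
\item The equivalence only yields a correspondence between the cotangent bundles, whose fibers may have positive dimension; \vspace{3pt}
\item When this correspondence is birational, it need not preserve the cotangent fibers, because $X$ is uniruled; \vspace{3pt}
\item The variety $T^*X$ is in general not proper over an affine variety, so we cannot use the minimal model program to factor the birational map into flops.
\end{enumerate}
\par\smallskip

We also show that neither the exception nor the assumption in Theorem \ref{main} can be removed.

\begin{theorem}\label{examples}
\begin{enumerate}
\item[(i)] For every $n\ge3$, there are non-isomorphic smooth projective $n$-folds $X$, $Y$ and an equivalence $\bD(X)\simeq\bD(Y)$ with a holonomic kernel.
\item[(ii)] There are smooth projective fourfolds $X$, $Y$ with $\bD(X)\simeq\bD(Y)$ and $\pi_1(X)\not\cong\pi_1(Y)$.
\end{enumerate}
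\end{theorem}

A smooth morphism with rationally connected fibers preserves the fundamental group, so in (ii) there is no common base as in Theorem \ref{main}. Two questions are left open: whether the fibers in Theorem \ref{main} can be taken to be flag varieties, and whether the assumption is needed when $X$ is simply connected. \par\smallskip

Section \ref{prelim} collects what we need about quotients, kernels, reduction modulo $p$ and birational maps. Section \ref{smoothsec} contains a smoothness criterion for fibrations. The results stated above are proved in Section \ref{proofs}.

\section{Preliminary results}\label{prelim}

Varieties are irreducible, and are defined over $\CC$ unless another field is specified. We use the following notation and terminology. \medskip

\noindent $\bullet$ $\XX=T^*X$ and $\YY=T^*Y$, with $\Gm$ acting by scaling the fibers. A $\Gm$-stable subset is called {\it conic}. Note that a complete subvariety of $\XX$ is finite over $X$. \smallskip

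\noindent $\bullet$ $\lambda$ is the Liouville form of a cotangent bundle, and $\omega=d\lambda$. \smallskip

\noindent $\bullet$ A closed subset $U\subset V\times Q$ is {\it biproper} if it is proper over both factors. Its fibers are written $U_v\subset Q$ and $U_q\subset V$. A composite of biproper correspondences is biproper. \smallskip

\noindent $\bullet$ A birational map is {\it biproper} if the closure of its graph is. \medskip

A conic biproper subset of $\XX\times\YY$ contains no pair $(\xi,\eta)$ in which exactly one covector is zero. Hence, given Hermitian metrics on $X$ and $Y$, compactness provides $c>0$ such that on this subset
\begin{equation}\label{norms}
c^{-1}|\xi|\le|\eta|\le c|\xi|.
\end{equation}

\subsection{Quotients by proper relations}

\begin{lemma}\label{quot}
Let $V$ and $Q$ be quasi-projective varieties over an algebraically closed field, with $V$ normal. Let $U\subset V\times Q$ be biproper and surjective over $V$. Call two points of $V$ equivalent if they are joined by a chain of connected components of fibers $U_q$. Then there are a dense open $V^0\subset V$ and a proper surjection $\pi:V^0\to B$ onto an affine variety whose fibers are equivalence classes. Any two points in a fiber are joined by a chain of uniformly bounded length.
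\end{lemma}

\begin{proof}
For complete $V$ and $Q$ this is \cite[Theorem IV.4.16]{Kol}, applied to the Stein factorization of $U\to Q$; one shrinks the base to make it affine. In general, take compactifications $\overline V$ and $\overline Q$, with $\overline V$ normal. Since $U$ is biproper, $\overline U\setminus U$ lies in $(\overline V\setminus V)\times(\overline Q\setminus Q)$. So $V$ is a union of classes for $\overline U$, and we discard the fibers outside $V$.
\end{proof}

Since $B$ is affine, every complete connected subset of $V^0$ lies in a fiber of $\pi$. We will combine this with the fact that, in a proper family, being contained in $V^0$ is an open condition.

\subsection{Kernels}

We recall two general facts. First, the bounded derived category of an abelian category has a unique dg enhancement \cite{CNS}. Second, $\bD(X)$ is the category of compact objects in the compactly generated dg category of quasi-coherent $\DD_X$-modules, and continuous functors between such dg categories correspond to kernels, with composition corresponding to convolution \cite{BN,DG}. Here a {\it kernel} is a complex $K$ of quasi-coherent $(\DD_Y,\DD_X)$-bimodules on $X\times Y$, and it defines the functor
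$$
\Phi_K(N)=R{\rm pr}_{Y*}(K\otimes^L_{\DD_X}N).
$$
So if $\bD(X)\simeq\bD(Y)$, there are kernels $K$ and $K'$ with
\begin{equation}\label{inverse}
K'\circ K\cong\DD_X,\qquad K\circ K'\cong\DD_Y.
\end{equation}
We fix them, taking $K$ holonomic in the second case of Theorem \ref{main}.

\begin{lemma}\label{coherent}
One has $\dim Y=n$. The complex $K$ is bounded, and its cohomology is coherent over each of the subalgebras $\OO_X\boxtimes\DD_Y$ and $\DD_X^{\rm op}\boxtimes\OO_Y$. The analogous statement holds for $K'$.
\end{lemma}

\begin{proof}
By Kashiwara's lemma, the self-extension algebra of the bimodule $\DD_X$ is $H^*(X,\CC)$. Thus \eqref{inverse} gives $H^*(X,\CC)\cong H^*(Y,\CC)$, and the dimensions agree. \par\smallskip

The structure sheaf of the diagonal of $X\times X$ lies in the thick subcategory generated by the sheaves $L_1\boxtimes L_2$, with $L_i$ line bundles. Convolving with $K$ over $\OO_X$, we see that $K$, as a complex of $\OO_X\boxtimes\DD_Y$-modules, lies in the thick subcategory generated by the complexes $L_1\boxtimes\Phi_K(\DD_X\otimes L_2)$. These are bounded and coherent. For the other subalgebra, use the equivalence that $K$ induces on right modules.
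\end{proof}

\subsection{Reduction modulo primes}\label{redsec}

Choose a finitely generated subring $R\subset\CC$, smooth over $\mathbb Z$, over which $X$ and $Y$ have smooth projective models. Differential operators over $R$ are the crystalline ones. Choose bounded coherent models $K_R$ and $K'_R$. After enlarging $R$, their terms and cohomology sheaves are $R$-flat by generic freeness. We may also assume that they satisfy Lemma \ref{coherent}, since this amounts to finitely many relations among local generators. \par\smallskip

The complex $K'_R$ lies in the thick subcategory generated by bimodules induced from external products of line bundles. Therefore Lemma \ref{coherent} and Serre's finiteness theorem show that both convolutions of $K_R$ with $K'_R$ are bounded and coherent. Convolution commutes with derived base change, so \eqref{inverse} holds over $R$ after a further enlargement. \par\smallskip

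Now take a homomorphism $R\to F=\overline{\mathbb F}_p$. By \cite[Section 2]{BMR}, $\DD_{X_F}$ is an Azumaya algebra of degree $p^n$ on the Frobenius twist $\XX_F'$ of $T^*X_F$, and similarly for $Y$. We set: \medskip

\noindent $\bullet$ $W\subset\XX'_F\times\YY'_F$ is the support of $K_F$ over the center; \smallskip

\noindent $\bullet$ $V_z$ is the simple $\DD_{X_F}$-module supported at a closed point $z\in\XX'_F$. \medskip

\noindent By Lemma \ref{coherent}, $W$ is finite over $X'_F\times\YY'_F$ and over $\XX'_F\times Y'_F$. So $W$ is biproper. The derived fiber of $K_F$ at $z$ is $\Phi_{K_F}(V_z)^{\oplus p^n}$. Hence $W_z$ is the support of $\Phi_{K_F}(V_z)$, and it is nonempty because $\Phi_{K_F}$ is an equivalence. \par\smallskip

To return to characteristic zero we will use the following estimate, which goes back to \cite{Bi,VdB}. Let $U$ be a smooth affine variety of dimension $2n$ with \'etale coordinates. Let $\partial_1,\dots,\partial_{2n}$ be the coordinate vector fields, and let $u_1,\dots,u_r$ generate $\OO(U)$. They embed $T^*U$ in an affine space, in which we measure degrees.

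\begin{lemma}\label{degree}
Let $N$ be a holonomic left or right $\DD(U)$-module, with a model over $R$. After enlarging $R$, the support of every reduction $N_F$ has dimension at most $2n$, and the degrees of its $2n$-dimensional components are bounded independently of the reduction.
\end{lemma}

\begin{proof}
Filter $\DD(U_R)$ by giving the $u_i$ weight $1$ and the $\partial_i$ a weight $w\ge1$ so large that the associated graded algebra is commutative. Take a good filtration $(N_j)$ of the model. Holonomicity gives $\dim N_j\le Cj^{2n}$ for $j\ge1$ over $\CC$, and by generic freeness the same bound holds for all reductions. \par\smallskip

The coordinates on the center are $u_i^p$ and $\partial_i^p$, which have weight at most $pw$. Let $\Gamma$ be a component of the support, of dimension $e$ and degree $\delta$. By the Azumaya property, $N_F|_\Gamma$ has generic rank at least $p^{2n}$. So, for some $j_0$ and for $j\to\infty$,
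$$
(1+o(1))\,p^{2n}\,\delta\, j^e/e!\ \le\ C(pwj+j_0)^{2n}.
$$
Thus $e\le2n$, and $\delta\le(2n)!\,Cw^{2n}$ if $e=2n$.
\end{proof}

\subsection{Biproper birational maps}\label{birsec}

In the next lemma, $\XX$ and $\YY$ may be any smooth quasi-projective varieties with trivial canonical bundles. Let $f:\XX\dashrightarrow\YY$ be a biproper birational map. We write: \medskip

\noindent $\bullet$ $\Gamma$ for the closure of the graph of $f$; \smallskip

\noindent $\bullet$ $\XX_e$ and $\YY_e$ for the indeterminacy loci of $f$ and $f^{-1}$; \smallskip

\noindent $\bullet$ $L$ for a globally generated line bundle on $\YY$ with positive degree on all complete curves. For $\YY=T^*Y$ we pull back a very ample bundle from $Y$. \medskip

\noindent By Zariski's main theorem, $\XX_e$ has codimension at least $2$, the fibers $\Gamma_z$ are connected, and $\dim\Gamma_z>0$ exactly for $z\in\XX_e$. The same holds on $\YY$.

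\begin{lemma}\label{flop}
The map $f$ restricts to an isomorphism $\XX\setminus\XX_e\cong\YY\setminus\YY_e$. Let $M$ be the line bundle on $\XX$ corresponding to $L$. Then:
\begin{enumerate}
\item[(i)] Every complete curve $C$ with $M\cdot C<0$ lies in $\XX_e$;
\item[(ii)] For a general point $y$ of any component of $\YY_e$, the fiber $\Gamma_y$ contains a rational curve $C$ with $M\cdot C<0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Jacobian of $f$ with respect to volume forms is regular on $\XX$, and its inverse is regular on $\YY$. As $f$ is biproper, $\OO(\XX)=\OO(\YY)$, so the Jacobian is a unit. Therefore $f$ and $f^{-1}$ are open immersions where they are defined. This proves the first assertion. The sections of $L$ extend to sections of $M$ that generate it off $\XX_e$, which gives (i). \par\smallskip

For (ii), choose a composite $b:\widetilde\YY\to\YY$ of blow-ups with smooth irreducible centers over $\YY_e$ such that $a=f^{-1}b$ is a morphism. Then $a^*M=b^*L+E$, where $E\ge0$ is the exceptional fixed part of the above sections. We claim that $b(E)=\YY_e$. Indeed, let $(z,y)\in\Gamma$ with $y\in\YY_e$. Then $z\in\XX_e$, so $\Gamma_z$ contains a curve through $y$. A curve in $a^{-1}(z)$ mapping onto it has negative intersection with $E$, and so lies in $E$. \par\smallskip

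Shrink $\YY$ around the generic point of the given component, so that all centers dominate this component. Write $E=\sum m_iE_i$, where $E_i$ is the total transform of the $i$-th exceptional divisor. Let $\ell_i$ be the strict transform of a general line in a general fiber of that divisor. Then $E_j\cdot\ell_i$ is $0$ for $j<i$, is $-1$ for $j=i$, and is nonnegative for $j>i$. If $E\cdot\ell_i\ge0$ for all $i$, descending induction gives $m_i\le0$ for all $i$. This is impossible, since $E$ is effective and nonzero. So $a^*M\cdot\ell_i=E\cdot\ell_i<0$ for some $i$, and we take $C=a(\ell_i)$.
\end{proof}

\begin{lemma}\label{iso}
If $X$ and $Y$ are smooth projective and $T^*X\cong T^*Y$ as varieties, then $X\cong Y$.
\end{lemma}

\begin{proof}
Restricting the isomorphism and its inverse to the zero sections and projecting, we get finite morphisms $g:X\to Y$ and $g':Y\to X$. They induce mutually inverse maps on Picard groups. So $g'g$ fixes an ample class and has degree one. Hence $g$ is finite and birational, and is an isomorphism.
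\end{proof}

\section{A smoothness criterion for fibrations}\label{smoothsec}

The result of this section does not involve $\DD$-modules. It extends a fibration from an open set, provided that its fibers stay uniformly parallel.

\begin{hypothesis}\label{hyp}
Let $X$ be a smooth projective variety with a Hermitian metric, and let $X^0\subset X$ be dense and open. Let $\varphi:X^0\to Z^0$ be a smooth proper surjection with connected fibers. Assume that there is $c>0$ such that
\begin{equation}\label{parallel}
|\varphi_x^*\zeta|\le c\,|\varphi_{x'}^*\zeta|
\end{equation}
whenever $\varphi(x)=\varphi(x')$ and $\zeta$ is a covector at this point. Put $m=\dim Z^0$ and $r=n-m$.
\end{hypothesis}

\begin{theorem}\label{smooth}
The relative tangent bundle of $\varphi$ extends to a subbundle of $T_X$. If the fibers are rationally connected, then $\varphi$ extends to a smooth morphism $X\to Z$ with rationally connected fibers, where $Z\supset Z^0$ is smooth and projective.
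\end{theorem}

We may assume that $r>0$. The proof rests on two lemmas about limits of fibers, taken in the Hausdorff metric. Chow varieties are compact, so every sequence of fibers has a subsequence converging to an algebraic set of pure dimension $r$.

\begin{lemma}\label{limit}
For each $x\in X$ there is an algebraic set $A_x$ of pure dimension $r$ such that, for every sequence $x_i\to x$ in $X^0$, the fibers through the $x_i$ converge to $A_x$. If $x'\in A_x$, then $A_{x'}=A_x$.
\end{lemma}

\begin{proof}
Let $x_i$ and $x_i'$ be two sequences in $X^0$ tending to $x$. Since $X\setminus X^0$ has real codimension at least $2$, we can join $x_i$ to $x_i'$ by a path in $X^0$ of length $\varepsilon_i\to0$. Project this path to $Z^0$, and lift it orthogonally to the fibers, starting from any point of the fiber through $x_i$. The length of the lift of a tangent vector at a point $u$ is its norm for the dual of the norm $|\varphi_u^*\zeta|$. So, by \eqref{parallel}, the lifted path has length at most $c\varepsilon_i$. By symmetry, the Hausdorff distance between the two fibers tends to zero. Both statements follow.
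\end{proof}

Let $N\subset\XX$ be the closure of the conormal bundle $\varphi^*T^*Z^0$.

\begin{lemma}\label{conormal}
If $x$ is a smooth point of $A_x$, then $N\cap T_x^*X$ annihilates $T_xA_x$.
\end{lemma}

\begin{proof}
Let $\xi=\lim\varphi^*_{x_i}\zeta_i$, with $x_i\to x$. The form $\varphi^*\zeta_i$ lifts the fiber through $x_i$ to a complete subvariety $S_i\subset\XX$ on which $\lambda$ vanishes. The $S_i$ belong to one algebraic family, and by \eqref{parallel} they stay in a compact subset of $\XX$. So a subsequence converges to an effective $r$-cycle $S$ in $\XX$ passing through $\xi$. \par\smallskip

For a K\"ahler form $\kappa$ on $\XX$, the integral of $\sqrt{-1}\,\lambda\wedge\overline\lambda\wedge\kappa^{r-1}$ over each $S_i$ is zero. The same is then true for $S$, so $\lambda$ vanishes on the smooth locus of its support. Each component of $S$ is finite over $X$, hence generically \'etale over a component of $A_x$. Thus its general point is a covector annihilating the tangent space of $A_x$. By continuity, $\xi$ annihilates $T_xA_x$.
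\end{proof}

\noindent{\it Proof of Theorem \ref{smooth}}.
Let $\Xi\subset\XX\times\XX$ be the closure of the set of pairs $(\varphi_x^*\zeta,\varphi_{x'}^*\zeta)$ occurring in \eqref{parallel}. Fix $x\in X$ and a smooth point $x'$ of $A_x=A_{x'}$. The fiber of $\Xi$ over $(x,x')$ is a cone on which $|\xi|\le c|\xi'|$. So it is finite over $N\cap T_{x'}^*X$, and by Lemma \ref{conormal} it has dimension at most $m$. By Lemma \ref{limit} and \eqref{parallel}, it maps onto $N\cap T_x^*X$. Hence $\dim (N\cap T_x^*X)\le m$. \par\smallskip

It follows that the conormal spaces of the fibers have only finitely many limits at $x$. By Zariski's main theorem, the corresponding rational section of the Grassmann bundle is regular. This proves the first statement. For the second, a regular foliation on a projective manifold with a compact rationally connected leaf is induced by a smooth morphism onto a projective manifold \cite[Corollary 2.11]{Ho}. All fibers are rationally connected, since this property is invariant in smooth proper families \cite[Theorem IV.3.11]{Kol}. \qed

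\section{Proof of Theorems \ref{main} and \ref{examples}}\label{proofs}

\subsection{Outline of the proof of Theorem \ref{main}}

There are three steps. \par\smallskip

1. We show that modulo $p$ the support $W$ contains the graph of a birational map, of degree bounded independently of $p$. This gives a biproper birational map $f:\XX\dashrightarrow\YY$ over $\CC$ (Proposition \ref{birational}). The assumption of Theorem \ref{main} is used only here. \par\smallskip

2. We modify $f$ so that its graph is the conormal variety of some $T\subset X\times Y$ (Lemma \ref{conic}). Chains of fibers of $T$ define fibrations on open subsets of $X$ and $Y$. Biproperness gives \eqref{parallel}, so Theorem \ref{smooth} extends them (Proposition \ref{base}). \par\smallskip

3. If $f$ is not an isomorphism, we find a rational curve in $\XX$ all of whose deformations stay within chains of fibers of $\Gamma$ (Lemma \ref{rigid}). These deformations fill out projective spaces (Proposition \ref{planes}).

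\subsection{The birational map}

We keep the notation of Subsection \ref{redsec}.

\begin{lemma}\label{finite}
Under the assumptions of Theorem \ref{main}, the projection $W\to\XX'_F$ is generically finite.
\end{lemma}

\begin{proof}
If $K$ is holonomic, then $\dim W\le2n$ by Lemma \ref{degree}. So assume that $s(X)\ne0$. To lighten notation, write $X$, $\XX$, $\YY$ for $X'_F$, $\XX'_F$, $\YY'_F$ in this proof and the next. \par\smallskip

Suppose that a component of $W$ of dimension greater than $2n$ dominates $\XX$. Its fibers over $\YY$ have positive dimension and cover $\XX$. So the fibers of the morphism $\pi:\XX^0\to B$ given by Lemma \ref{quot} have positive dimension. Let $\Xi$ be a component of the closure of $\XX^0\times_B\XX^0$ which dominates the first factor and has dimension $2n+e$, with $e>0$. Since chains have bounded length, $\Xi$ is biproper. If $A$ is a fiber of $\pi$, then $tA\subset\XX^0$ for general $t\in\Gm$, so $tA$ lies in a fiber. Hence the closure of $\XX^0\times_B\XX^0$ is conic, and so is $\Xi$. \par\smallskip

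Let $P$ be the bundle of lines in $\Omega_X$, and $h=c_1(\OO_P(1))$. Then $\dim P=2n-1$ and $h^{2n-1}=s(X)$. The projectivization of $\Xi$ has two morphisms $a,b$ to $P$, with $a$ surjective and $a^*h=b^*h$. Let $H$ be the pull-back to $P$ of an ample class on $X$. The degree $\delta$ of $b^*H^e$ on a general fiber of $a$ is positive, since this fiber is finite over $X$. We obtain
$$
\delta\, s(X)=a^*h^{2n-1}\cdot b^*H^e=b^*(h^{2n-1}H^e)=0,
$$
a contradiction.
\end{proof}

The next argument is familiar for Fourier--Mukai transforms of coherent sheaves; cf. \cite{Ka}.

\begin{lemma}\label{graph}
One of the components of $W$ is the closure of the graph of a birational map $\XX'_F\dashrightarrow\YY'_F$.
\end{lemma}

\begin{proof}
For general $z$, the complex $\Phi_{K_F}(V_z)$ has finite support, has only scalar endomorphisms, and has no negative self-extensions. So its support is one point $y$. Its top cohomology maps onto $V_y$, which embeds in its bottom cohomology. This gives a nonzero self-extension of nonpositive degree, which must be a scalar. Hence $\Phi_{K_F}(V_z)$ is a shift of $V_y$. \par\smallskip

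Choose a dense affine open $U\subset\XX$ such that $W|_U$ is finite over $U$ and maps into an affine open $U'\subset\YY$. Shrinking $U$, we may assume that the cohomology sheaves of $K_F|_U$ are locally free over $\OO_U$. Then only one of them is nonzero, and every function on $U'$ acts on each of its fibers by a scalar. This defines a morphism $f:U\to\YY$ with graph $W|_U$. \par\smallskip

Since $\Phi_{K_F}$ is an equivalence, $f$ is injective, hence dominant. The inverse functor sends $V_{f(z)}$ to a shift of $V_z$. So the same construction applies to $K'_F$, and it gives a rational inverse of $f$.
\end{proof}

\begin{proposition}\label{birational}
There is a biproper birational map $f:T^*X\dashrightarrow T^*Y$ over $\CC$.
\end{proposition}

\begin{proof}
Let $\Gamma_F$ be the component in Lemma \ref{graph}. Cover $X\times Y$ by finitely many affine open sets $U$ with \'etale coordinates. On each of them, regard the total cohomology of $K$ as a $\DD(U)$-module $N$. The module $\Ext^{2n}_{\DD(U)}(N,\DD(U))$ is holonomic, as its characteristic variety has codimension at least $2n$. By generic freeness, we may assume that its formation commutes with reduction. \par\smallskip

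Suppose that $\Gamma_F$ meets the cotangent bundle of $U'_F$. At the generic point of $\Gamma_F$ the center is a regular local ring of dimension $2n$, and $N_F$ is nonzero of finite length. So $\Ext^{2n}$ does not vanish there. Lemma \ref{degree} now bounds the degree of $\Gamma_F$ independently of the reduction. \par\smallskip

Since $F$ is perfect, we can undo the Frobenius twist. Compactify $\XX$ and $\YY$ over $R$ as projective bundles. The closures of the $\Gamma_F$ have bounded degree, so they belong to a family of subvarieties parametrized by an $R$-scheme of finite type. Consider the members which are birational over both factors and which meet neither $\XX\times(\overline\YY\setminus\YY)$ nor $(\overline\XX\setminus\XX)\times\YY$. They form a constructible set. Its image in $\Spec R$ contains all closed points, and hence the generic point.
\end{proof}

From now on we work over $\CC$ with the notation of Subsection \ref{birsec}. The roles of $X$ and $Y$ are now symmetric.

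\subsection{The common base}

\begin{lemma}\label{conic}
After composing $f$ with an automorphism of $\YY$, we may assume that $\Gamma$ is conic and that $\lambda_X=\lambda_Y$ on $\Gamma$.
\end{lemma}

\begin{proof}
Conjugate the automorphism $(t,z)\mapsto(t,tz)$ of $\Gm\times\XX$ by ${\rm id}\times f$. The result is a biproper birational self-map of $\Gm\times\YY$. It preserves the class of $L$, because $M$ is pulled back from $X$. By Lemma \ref{flop}(ii), it is an automorphism. So $f$ transports the scaling of $\XX$ to a regular action of $\Gm$ on $\YY$. Being an isomorphism in codimension one, $f$ also transports $\omega$ to a symplectic form $\omega'$ on $\YY$, of weight one for this action. \par\smallskip

Since $\Gamma$ is invariant and biproper, every point of $\YY$ has a limit as $t\to0$. If $y$ is fixed, then $\Gamma_y$ is complete and conic, so it lies in the zero section. Hence the fixed locus is complete. Let $Y_i$ be its components, and let $d_i$ be the number of negative tangent weights along $Y_i$. The Bia{\l}ynicki-Birula decomposition \cite{BB}, in the form of \cite[Section 1]{HR}, gives for the Betti numbers
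$$
b_j(\YY)=\sum_i b_{j-2d_i}(Y_i).
$$
The form $\omega'$ pairs the weights $w$ and $1-w$, so $d_i+\dim Y_i=n$. Thus the number of components is $b_{2n}(\YY)=b_{2n}(Y)=1$. \par\smallskip

Let $Y_1$ be the fixed locus. Then $d_1=0$, so all weights are $0$ or $1$, and the limit map $\YY\to Y_1$ is a vector bundle on which $\Gm$ acts by scaling. The contraction of $\omega'$ with the Euler field has weight one and vanishes on that field. So it is the pull-back of the Liouville form under a bundle map $\YY\to T^*Y_1$. This map is an isomorphism, since $\omega'$ is nondegenerate. Finally, $Y_1\cong Y$ by Lemma \ref{iso}.
\end{proof}

Let $T\subset X\times Y$ be the image of $\Gamma$. A conic Lagrangian subvariety is a conormal variety. So, for every smooth point $(x,y)$ of $T$,
\begin{equation}\label{conormalT}
\Gamma\cap(T_x^*X\times T_y^*Y)\supset\{(\xi,\eta):\ (\xi,-\eta)\text{ annihilates the tangent space of }T\}.
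\end{equation}

\begin{proposition}\label{base}
There are smooth morphisms $\varphi:X\to Z$ and $\psi:Y\to Z$ onto a smooth projective variety, with rationally connected fibers, such that $T\subset X\times_ZY$.
\end{proposition}

\begin{proof}
Let $\widetilde\YY$ be as in the proof of Lemma \ref{flop}. The fiber of $T$ over $y\in Y$ is the image in $X$ of the preimage of $T^*_yY$ in $\widetilde\YY$. Rational curves lift to a blow-up with smooth center, and the fibers of such a blow-up are projective spaces. So every fiber of $T\to Y$ is rationally chain connected. The same holds for $T\to X$. \par\smallskip

Apply Lemma \ref{quot} to $T$ on both sides. Since the fibers of $T$ are connected, $T$ matches the equivalence classes in $X$ bijectively with those in $Y$. A general point of $T$ lies over both open sets, so the two bases are birational. After shrinking them we obtain smooth proper morphisms
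$$
\varphi:X^0\to Z^0,\qquad\psi:Y^0\to Z^0.
$$
For $(x,y)\in T$, one has $x\in X^0$ if and only if $y\in Y^0$, and then $\varphi(x)=\psi(y)$. The fibers are smooth and rationally chain connected, hence rationally connected \cite[Theorem IV.3.10]{Kol}. \par\smallskip

Take such a point $(x,y)$ and a covector $\zeta$ at $\varphi(x)$. Then $(\varphi_x^*\zeta,\psi_y^*\zeta)\in\Gamma$. This follows from \eqref{conormalT} at smooth points of $T$, and by continuity at the others. So \eqref{norms} gives
\begin{equation}\label{compare}
c^{-1}|\varphi_x^*\zeta|\le|\psi_y^*\zeta|\le c|\varphi_x^*\zeta|.
\end{equation}
Chains have bounded length, so $\varphi$ and $\psi$ satisfy Hypothesis \ref{hyp}. By Theorem \ref{smooth}, they extend to smooth morphisms $X\to Z$ and $Y\to Z'$ with rationally connected fibers. \par\smallskip

Choose Hermitian metrics on $Z$ and $Z'$. The extended morphisms are submersions of compact manifolds, so by \eqref{compare} the two metrics are uniformly equivalent on $Z^0$. Thus the identity of $Z^0$ extends to a homeomorphism $Z\to Z'$ of the metric completions. It is an isomorphism by Riemann's extension theorem. The inclusion $T\subset X\times_ZY$ holds by continuity.
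\end{proof}

\subsection{Existence of planes}

Suppose that $f$ is not an isomorphism, so that $\XX_e\ne\emptyset$. We introduce some more notation. \medskip

\noindent $\bullet$ $\Delta_1\subset\XX\times\XX$ is the set of pairs $(z,z')$ with $\Gamma_z\cap\Gamma_{z'}\neq\emptyset$, and $\Delta_\ell$ is its $\ell$-fold composite. Each $\Delta_\ell$ is biproper. \smallskip

\noindent $\bullet$ A {\it class} is an equivalence class for $\bigcup_\ell\Delta_\ell$. The set $\XX_e$ is a union of classes, and each class lies over a fiber of $\varphi$. \smallskip

\noindent $\bullet$ For a subvariety $V\subset\XX$, the number $\beta(V)$ is the least dimension of an algebraic family of closed subsets, each contained in a class, which covers a dense subset of $V$. \medskip

Since $\CC$ is uncountable, a subvariety $A$ contained in a class satisfies $A\times A\subset\Delta_\ell$ for some $\ell$, so $A$ is complete. If the general member of an irreducible family of subvarieties lies in a class, then one $\ell$ works for all members and all their limits. In particular, the family defining $\beta(V)$ can be taken to consist of subsets of $V$, to be biproper, and to cover all of $V$. It follows that every subvariety $V'$ of $\Delta_\ell(V)$ has $\beta(V')\le\beta(V)$.

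\begin{lemma}\label{rigid}
There is a subset $\Sigma\subsetneq\XX_e$, which is both a union of classes and a countable union of closed subvarieties, with the following property. Let $\nu:\PP^1\to\XX$ have $\deg\nu^*M<0$ and image in a class outside $\Sigma$. Let $(\nu_t)$ be an irreducible family of morphisms containing $\nu$. Then there is $\ell$ such that $\nu_t(\PP^1)\times\nu_t(\PP^1)\subset\Delta_\ell$ for all $t$. Moreover, the pull-back of $T_X$ along $\nu$ is globally generated.
\end{lemma}

\begin{proof}
Let $\beta_0$ be the largest value of $\beta$ on the components of $\XX_e$. For each component $V$ with $\beta(V)=\beta_0$, apply Lemma \ref{quot} to the normalization $\widetilde V$ and the family defining $\beta(V)$. We get $\pi:\widetilde V^0\to B$ with $\dim B\le\beta_0$, whose fibers map into classes. After shrinking $B$, we may assume that $\pi$ is flat. The complement $\widetilde V\setminus\widetilde V^0$ is covered by the limits of fibers which are not themselves fibers. These form a family of dimension less than $\beta_0$. \par\smallskip

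Let $\Sigma$ be the union of the classes which meet either the image of some $\widetilde V\setminus\widetilde V^0$, or a component of $\XX_e$ with $\beta<\beta_0$. It is a countable union of subvarieties with $\beta<\beta_0$. So $\Sigma\ne\XX_e$. \par\smallskip

By Lemma \ref{flop}(i), all the $\nu_t$ map into one component $V$ of $\XX_e$. Since $\nu$ avoids $\Sigma$, we have $\beta(V)=\beta_0$, and the preimage of $\nu(\PP^1)$ in $\widetilde V$ lies in $\widetilde V^0$. The same then holds for general $t$. Thus $\nu_t(\PP^1)$ lies in a class for general $t$, and the first assertion follows. \par\smallskip

If the pull-back of $T_X$ is not globally generated, then the pull-back of $\Omega_X$ has a nonzero section $\sigma$ vanishing at some $u_0\in\PP^1$. Apply the first assertion to $\nu_t=\nu+t\sigma$. For $u$ with $\sigma(u)\ne0$, the affine line $\nu(u)+\CC\sigma(u)$ lies in the complete set $\Delta_\ell(\nu(u_0))$. This is impossible.
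\end{proof}

The dimension count below follows the one used for symplectic contractions in \cite{CMS,Wi}. Lemma \ref{rigid} takes the place of the contraction.

\begin{proposition}\label{planes}
The variety $X$ is swept out by planes contained in fibers of $\varphi$.
\end{proposition}

\begin{proof}
The points $y\in\YY_e$ for which $\Gamma_y$ meets $\Sigma$ form a countable union of closed sets, different from $\YY_e$. So, by Lemma \ref{flop}(ii), some class outside $\Sigma$ contains a rational curve on which $M$ is negative. Among all such curves, choose one of minimal degree with respect to an ample class $H$ on $X$. Let $\nu$ be its normalization, and let $\HH$ be a component of $\Hom(\PP^1,\XX)$ containing $\nu$. \par\smallskip

We claim that $\dim\HH\ge2n+1$. Indeed, $\XX$ is the fiber at $t=0$ of the family of cotangent bundles twisted by $t\,c_1(H)$. The total space is smooth of dimension $2n+1$, with trivial canonical bundle. The other fibers contain no complete curve, since the pull-back of $H$ to its normalization would carry a connection. So the claim follows from the usual lower bound for spaces of morphisms \cite[Theorem II.1.2]{Kol}. \par\smallskip

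Let $V\subset\XX_e$ be the closure of the union of the curves in $\HH$, and let $k\ge2$ be its codimension in $\XX$. Let $\Lambda\subset V\times V$ be the closure of the image of $\HH$ under evaluation at $0$ and $\infty$. By Lemma \ref{rigid}, $\Lambda\subset\Delta_\ell$ for some $\ell$. A very general $z\in V$ lies outside $\Sigma$, and the curves through $z$ stay in the complete set $\Delta_\ell(z)$. They cannot degenerate to a reducible or nonreduced cycle, because some component of that cycle would contradict minimality. By bend and break, only finitely many of them pass through a given second point. So $\dim\Lambda=\dim\HH-1\ge2n$, and the general fiber $\Lambda_z$ has dimension at least $k$. \par\smallskip

There are no regular $1$-forms on $\PP^1$. So, over the smooth locus of $\HH_{\rm red}$, the pull-back of $\omega$ to $\HH\times\PP^1$ comes from $\HH$. Therefore a general curve in $\HH$ is tangent to the kernel of $\omega|_V$, and ${\rm pr}_1^*\omega={\rm pr}_2^*\omega$ on $\Lambda$. The second fact shows that $\Lambda_z$ is tangent to this kernel too. The kernel has rank at most $k$. Hence it has rank $k$, the variety $V$ is coisotropic, and $\Lambda_z$ is the closure of the leaf through $z$. \par\smallskip

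The normalization of $\Lambda_z$ is a projective variety of dimension $k$. It carries a maximal family of rational curves which joins two general points and which does not split at a general point. By \cite[Theorem 0.1]{CMS}, such a normal variety is $\PP^k$, and the curves are its lines. By Lemma \ref{rigid}, the pull-back of $T_X$ is globally generated on every line. So each $\PP^2\subset\PP^k$ gives a plane in a fiber of $\varphi$. \par\smallskip

It remains to check that $V$ dominates $X$. If it does not, the symplectic orthogonal of a general tangent space of $V$ contains a nonzero vector tangent to a cotangent fiber. This orthogonal is the tangent space of the leaf. But the leaves are generically immersed in $X$, since their closures are finite over $X$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{main} and Corollary \ref{cor}}

Proposition \ref{base} gives $Z$, $\varphi$ and $\psi$. If $f$ is an isomorphism, then $X\cong Y$ by Lemma \ref{iso}. Otherwise Proposition \ref{planes} applies to $X$, and by symmetry to $Y$. This proves Theorem \ref{main}. \par\smallskip

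For the corollary, suppose that $X\not\cong Y$. The fibers of $\varphi$ contain planes, which excludes case (i) and the case of curves. If $n=2$, then $X$ and $Y$ are finite images of $\PP^2$. So they are rational surfaces of Picard number one, and both are $\PP^2$. This excludes case (ii). \par\smallskip

If $X$ has Picard number one, then $M$ is the pull-back of an anti-ample bundle $M_0$ on $X$, by Lemma \ref{flop}(ii). As $M$ has a nonzero section, $H^0(X,{\rm Sym}^jT_X\otimes M_0)\ne0$ for some $j$. So $T_X$ is big, which excludes case (iii). \par\smallskip

Finally, a smooth hypersurface of degree $d$ and dimension $n$ has
$$
s(X)=d\binom{2n}{n-1}\Big(\frac{2n+1}{n}-d\Big),
$$
which is nonzero for $n\ge2$. For $n=2$ we apply (ii). For $n\ge3$ and $d\ge3$, the Picard number is one and $T_X$ is not pseudoeffective \cite{HLS}, so we apply (iii). \qed

\subsection{Proof of Theorem \ref{examples}}

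(i) Let $E=\OO^{n-1}\oplus\OO(1)$ on $\PP^1$, and put $X=\PP(E)$ and $Y=\PP(E^*)$. For $n\ge3$, an isomorphism $X\cong Y$ must preserve the fibrations. It would give $E^*\cong E(j)$ for some $j$, so that $-1=1+nj$. This is impossible. \par\smallskip

The equivalence is a relative Radon transform; cf. \cite{Br}. Let $j:U\to X\times_{\PP^1}Y$ be the complement of the incidence divisor, and consider the constructible kernels $j_!\CC$ and $Rj_*\CC$. Take $x,x'$ in one fiber of $X$. They define hyperplanes $H_x,H_{x'}$ in the corresponding fiber $P$ of $Y$. If $x\ne x'$, the stalk of the convolution at $(x,x')$ is
$$
H^*(P\setminus H_{x'},\,H_x\setminus H_{x'})=H^*(\CC^{n-1},\CC^{n-2})=0.
$$
On the diagonal, the convolution is the direct image with compact supports of $\CC$ under the affine bundle $U\to X$, which is $\CC[2-2n]$. The convolution in the other order is computed in the same way. By the Riemann--Hilbert correspondence, we obtain regular holonomic kernels that are mutually inverse up to shift. \par\medskip

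(ii) Let $C$ be the genus two curve $v^2=u^5-u$. The automorphisms
$$
\sigma(u,v)=(-u,iv),\qquad\tau(u,v)=(1/u,\,iv/u^3)
$$
generate a quaternion group $G$ of order $8$, whose center is generated by the hyperelliptic involution. By \cite{Se}, $G$ acts freely on some simply connected smooth projective surface $S$. Put
$$
X=(\Pic^0C\times S)/G,\qquad Y=(\Pic^1C\times S)/G.
$$
The torsor $\Pic^1C$ is an equivariant version of the one attached to a principal polarization in \cite{PS}. \par\smallskip

We claim that $G$ has no fixed point on $\Pic^1C$. A fixed point of the center is a theta characteristic. These correspond to the six branch points $0,\infty,\pm1,\pm i$, and to their partitions into two triples. No branch point is fixed by both $\sigma$ and $\tau$. As each of $\sigma$ and $\tau$ fixes a branch point, a $G$-stable partition would consist of two $G$-stable triples. But all orbits have two elements. This proves the claim. \par\smallskip

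The groups $\pi_1(X)$ and $\pi_1(Y)$ consist of the affine transformations of $\CC^2$ that lift the action of $G$ on $\Pic^0C$ and on $\Pic^1C$, respectively. The first contains a subgroup of order $8$. Such a subgroup of the second would map onto $G$ and would fix a point of $\CC^2$, contrary to the claim. So $\pi_1(X)\not\cong\pi_1(Y)$. \par\smallskip

Now let $\Theta\subset\Pic^1C$ be the image of $C$. The bundle $L=\OO(\Theta)$ is $G$-linearized, and so is the pull-back $L'$ of $L^{-1}$ under inversion $\Pic^{-1}C\to\Pic^1C$. Let $\mu:\Pic^1C\times\Pic^{-1}C\to\Pic^0C$ be the addition map. Since $\Theta$ is a principal polarization, the family of restrictions of $L\boxtimes L'$ to the fibers of $\mu$ is a Poincar\'e bundle, up to a twist from the base. So $R\mu_*(L\boxtimes L')\cong\OO_0[-2]$ by \cite{Mu}, with $G$ acting through a character $\chi$. \par\smallskip

Induction from $\OO$-modules to right $\DD$-modules commutes with external products and with direct images. Hence the additive convolution of $L\otimes\DD$ with $L'\otimes\DD$ is $\delta_0\otimes\chi[-2]$. Convolution with these two modules along the first factor gives functors, in both directions, between the $G$-equivariant derived categories of quasi-coherent $\DD$-modules on $\Pic^0C\times S$ and on $\Pic^1C\times S$. Both composites are the twist by $\chi[-2]$, so the functors are equivalences. Since $G$ acts freely, passing to compact objects gives $\bD(X)\simeq\bD(Y)$. \qed

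\end{document}
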